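\documentclass[11pt]{amsart}
\usepackage[hmargin=32mm,vmargin=34mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{rmk}[Thm]{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\Qbar}{\overline{\QQ}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\PP}{\mathcal{P}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Imm}{Im}

\begin{document}

\title{On the transcendence type of quasi-period ratios}
\author{Claude}
\date{Autonomous unpublished manuscript}

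\begin{abstract}
Let $\omega$ be a nonzero period of an elliptic curve over $\Qbar$ and let $\eta$ be the corresponding quasi-period of the Weierstrass $\zeta$-function. We prove a transcendence measure for $\eta/\omega$ that is optimal up to logarithmic factors in the degree. It shows that the transcendence type of $\eta/\omega$ is exactly $2$, and that its Mahler exponents satisfy $w_d\ll d\log 2d$, as in Feldman's theorem on $\pi$. The proof uses a determinant of Fourier coefficients of quasimodular forms, whose size is cancelled to leading order by congruences between Eisenstein series.
\end{abstract}
\maketitle

\section{Introduction}

Once a number $\theta\in\CC$ is known to be transcendental, one asks how small $|P(\theta)|$ can be for a nonzero polynomial $P\in\ZZ[X]$. Write $H(P)$ for the largest absolute value of a coefficient of $P$. The \emph{Mahler exponent} $w_d(\theta)$ is the supremum of the numbers $w$ for which
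\[
0<|P(\theta)|\leq H(P)^{-w}
\]
has infinitely many solutions of degree at most $d$. Following Lang \cite{lang}, the \emph{transcendence type} of $\theta$ is the infimum of the numbers $\lambda$ for which
\[
-\log|P(\theta)|\ll (\deg P+\log H(P))^{\lambda}.
\]
By the box principle the type is at least $2$ and $w_d(\theta)\geq (d-1)/2$. For real $\theta$ one even has $w_d(\theta)\geq d$ (see \cite{bugeaud}). The classical transcendental constants are expected to have type $2$, and to be $S$-numbers, which means that $w_d\ll d$ (see \cite{lang} and \cite[Section 5]{AF}). Among periods, the model result is Feldman's theorem \cite{feldman} that $\pi$ has type $2$ and satisfies $w_d(\pi)\ll d\log 2d$.

This paper concerns the corresponding problem for the quasi-periods of an elliptic curve. Let $\Lambda\subset\CC$ be a lattice whose invariants $g_2,g_3$ are algebraic, and let $\zeta_\Lambda$ be its Weierstrass $\zeta$-function. The \emph{quasi-period} attached to a nonzero $\omega\in\Lambda$ is
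\[
\eta=\zeta_\Lambda(w+\omega)-\zeta_\Lambda(w).
\]
Schneider \cite{schneider} proved that $\eta/\omega$ is transcendental. Up to algebraic affine transformations, these numbers include the quotient $E/K$ of the complete elliptic integrals at an algebraic modulus, as well as $\pi^2/\Gamma(1/4)^4$.

\smallskip

Schneider's theorem has been made quantitative in several ways. Masser \cite{masser} and Reyssat \cite{reyssat} obtained measures by working with the elliptic functions of $\Lambda$. Their lower bounds decay faster than any power of the height, so they give no information on $w_d$.

A second approach starts from Chudnovsky's theorem that $\pi/\omega$ and $\eta/\omega$ are algebraically independent. Chudnovsky \cite{chud} stated a measure of algebraic independence, and saw that the theory of $G$-functions leads to a polynomial dependence on the height. Measures of this kind were established by Philibert \cite{philibert}, Philippon \cite{philippon} and, with explicit constants in two cases, Bruiltet \cite{bruiltet}; see also Grinspan \cite{grinspan}. Applied to polynomials in one variable, they show that $\eta/\omega$ has type at most $3$ and that
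\[
w_d(\eta/\omega)\ll d^2(\log 2d)^2.
\]
We know of no better bound for $w_d(\eta/\omega)$ in the literature. The exponent of $d$ cannot be lowered along this route, since it is optimal for polynomials in two variables.

Finally, there are sharper results on \emph{rational} approximation. Cohen and Zudilin \cite{CZ} obtained explicit irrationality measures for gamma quotients from continued fractions. Recently OpenAI \cite{openai} showed that the irrationality exponent of $\pi$ is $2$, and G.~V.\ and D.~V.~Chudnovsky \cite{CC} proved the same for real periods of elliptic curves with complex multiplication.

\smallskip

Our main result is the following approximation measure, in which $h$ denotes the absolute logarithmic Weil height. No assumption on complex multiplication is made.

\begin{Thm}\label{thm:main}
Let $\Lambda$ be a lattice with algebraic invariants, let $\omega\in\Lambda\setminus\{0\}$, and let $\eta$ be its quasi-period. There is a constant $C=C(\Lambda,\omega)$ such that every algebraic number $\xi$ of degree at most $d$ satisfies
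\begin{equation}\label{eq:main}
\log\left|\frac{\eta}{\omega}-\xi\right|\geq -C\,d^2\log(2d)\left(h(\xi)+(\log 2d)^2\right).
\end{equation}
\end{Thm}

This determines the transcendence type, and it determines the growth of the Mahler exponents up to a factor $\log 2d$.

\begin{Thm}\label{thm:poly}
Let $\theta$ be a transcendental number that is algebraic over $\QQ(\eta/\omega)$, for instance $\theta=\eta/\omega$. There is a constant $C=C(\theta)$ such that every nonzero $P\in\ZZ[X]$ of degree at most $d$, where $d\geq1$, satisfies
\[
\log|P(\theta)|\geq -C\,d\log(2d)\left(\log H(P)+d(\log 2d)^2\right).
\]
In particular, the transcendence type of $\theta$ equals $2$, and
\[
\frac{d-1}{2}\leq w_d(\theta)\leq C\,d\log(2d)\qquad\text{for all }d\geq1.
\]
\end{Thm}

\begin{rmk}
We do not prove that $\eta/\omega$ is an $S$-number. Theorem~\ref{thm:poly} falls short of this by the factor $\log 2d$, as does Feldman's theorem for $\pi$. Remark~\ref{rmk:log} explains where the factor arises.
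\end{rmk}

The proof takes place on the modular curve. As in the work of Barr\'e-Sirieix, Diaz, Gramain, and Philibert \cite{BDGP} and of Nesterenko \cite{nesterenko}, it exploits the integrality and moderate growth of Fourier coefficients. As in Andr\'e's proof \cite{andre96} of Chudnovsky's theorem, it differentiates periods with respect to an algebraic parameter. We combine the two in an interpolation determinant in the sense of Laurent \cite{laurent}. Its columns are indexed by quasimodular forms of weight $k$ and depth at most $N$. Most of its rows are Fourier coefficients, and the others are Taylor coefficients attached to the conjugates of $\xi$.

The central point is a cancellation. The determinant has size $M\approx Nk/12$, and Hecke's bound contributes $\frac12Mk\log N$ to the logarithm of its absolute value. On the other hand, the congruences
\[
E_{p-1}E_2\equiv E_{p+1}\pmod p
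\]
contribute about $Mk/(2p)$ to its $p$-adic valuation for each prime $p$ between $k/N$ and $k$. By Mertens' theorem these contributions add up to $\frac12Mk\log N$ as well, and only an error $O(Mk)$ is left.

\smallskip

Section~\ref{sec:prelim} collects background on heights, quasimodular forms, and the hypergeometric equation. Section~\ref{sec:fourier} contains the two estimates for Fourier coefficients just described. In Section~\ref{sec:taylor} we introduce the Taylor coefficients and prove a zero estimate by means of vector-valued modular forms. Theorems~\ref{thm:main} and~\ref{thm:poly} are proved in Sections~\ref{sec:det} and~\ref{sec:poly}, and Section~\ref{sec:examples} applies them to some classical constants.

\section{Preliminaries}\label{sec:prelim}

\subsection{Heights}
Let $K$ be a number field of degree $e$. We write $\Sigma_\infty$ for the set of embeddings $K\to\CC$, and $\Sigma_p$ for the set of embeddings $K\to\Qbar_p$, where $|p|_p=1/p$. Each of these sets has $e$ elements. For $\alpha\in K$ we have
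\begin{equation}\label{eq:height}
h(\alpha)=\frac1e\sum_{v}\sum_{\sigma\in\Sigma_v}\log^+|\sigma\alpha|_v,
\end{equation}
where $v$ runs over $\infty$ and the primes. For $\alpha\neq0$ the product formula reads
\begin{equation}\label{eq:product}
\sum_{v}\sum_{\sigma\in\Sigma_v}\log|\sigma\alpha|_v=0.
\end{equation}

\subsection{Quasimodular forms}\label{sec:qm}
For $\tau$ in the upper half-plane $\HH$ let $q=e^{2\pi i\tau}$. We denote by $E_k$ the Eisenstein series of weight $k$ for $\SL_2(\ZZ)$ with constant term $1$, and we put
\[
\Delta=E_4^3-E_6^2=1728\,q+\cdots.
\]
The functions $E_2,E_4,E_6$ are algebraically independent over $\CC$, so we may regard a quasimodular form as a polynomial in them. We write $a_l(f)$ for the coefficient of $q^l$ in $f$, and $\ord_\infty f$ for the least $l$ with $a_l(f)\neq0$. A general reference is \cite{zagier}.

Since $-\Delta$ is monic of degree $2$ in $E_6$, the monomials
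\begin{equation}\label{eq:monomial}
E_2^{\,b}E_4^{\,\alpha}E_6^{\,\beta}\Delta^m,\qquad b,\alpha,m\geq0,\quad \beta\in\{0,1\},
\end{equation}
form a $\ZZ$-basis of $\ZZ[E_2,E_4,E_6]$.

\begin{Def}
For even $k\geq0$ and $N\geq0$, let $\mathcal{B}(k,N)$ be the set of monomials \eqref{eq:monomial} of weight $k$ with $b\leq N$ and $m\geq1$, and let $V(k,N)$ be their $\ZZ$-span.
\end{Def}

Thus $V(k,N)$ consists of the integer polynomials of weight $k$ that have degree at most $N$ in $E_2$ and are divisible by $\Delta$. Its rank is the sum of the dimensions of the spaces of cusp forms of weights $k-2b$, for $0\leq b\leq N$. The space of cusp forms of even weight $w$ has dimension between $(w-14)/12$ and $\max(w,0)/12$. Hence
\begin{equation}\label{eq:rank}
\frac{(N+1)(k-N-14)}{12}\leq \rk V(k,N)\leq\frac{(N+1)k}{12}.
\end{equation}

We shall use the two functions
\[
z=\frac{\Delta}{E_4^3}=\frac{1728}{j},\qquad u=\frac{E_2E_4}{E_6}.
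\]
Suppose that $12\mid k$. Then $b+\beta$ is even for every monomial $f\in\mathcal{B}(k,N)$, and we put
\begin{equation}\label{eq:Pf}
P_f(Z,U)=U^bZ^m(1-Z)^{(b+\beta)/2}.
\end{equation}
The degree of $P_f$ in $Z$ is at most $k$. We extend the map $f\mapsto P_f$ linearly. Because $E_6^2=(1-z)E_4^3$, we have for an indeterminate $X$
\begin{equation}\label{eq:dehom}
f(X,E_4,E_6)=E_4^{k/4}\,P_f\!\left(z,\frac{XE_4}{E_6}\right).
\end{equation}

\subsection{Quasi-periods}
The forms $E_4$ and $E_6$ have no zeros in the half-plane $\Imm\tau>1$. The next lemma allows us to work there.

\begin{Lem}\label{lem:reduce}
In the situation of Theorem~\ref{thm:main} there are $\tau_0\in\HH$ with $\Imm\tau_0>1$ and algebraic numbers $\alpha_1\neq0$ and $\alpha_0$, such that $z(\tau_0)$ is algebraic and $\eta/\omega=\alpha_1u(\tau_0)+\alpha_0$.
\end{Lem}

\begin{proof}
The quasi-period is additive in $\omega$, so we may assume that $\Lambda=\omega(\ZZ+\ZZ\tau)$ with $\tau\in\HH$. Choose a positive integer $n$ such that $\tau_0=n\tau$ has imaginary part greater than $1$. The sublattice $\Lambda'=\omega(\ZZ+\ZZ\tau_0)$ again has algebraic invariants $g_2',g_3'$, and therefore $z(\tau_0)$ is algebraic. Comparing poles and constant terms at the origin gives
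\[
\wp_\Lambda(w)=\sum_{\lambda\in\Lambda/\Lambda'}\wp_{\Lambda'}(w+\lambda)-s,
\qquad s=\sum_{0\neq\lambda\in\Lambda/\Lambda'}\wp_{\Lambda'}(\lambda)\in\Qbar.
\]
Integrating from $w$ to $w+\omega$, we find $\eta=n\eta'+s\omega$, where $\eta'$ is the quasi-period of $\omega$ for $\Lambda'$. The classical formulas
\[
E_2(\tau_0)=\frac{3\omega\eta'}{\pi^2},\qquad
E_4(\tau_0)=\frac34\left(\frac{\omega}{\pi}\right)^4g_2',\qquad
E_6(\tau_0)=\frac{27}{8}\left(\frac{\omega}{\pi}\right)^6g_3'
\]
show that $g_2'g_3'\neq0$ and $u(\tau_0)=\dfrac{2g_2'}{3g_3'}\cdot\dfrac{\eta'}{\omega}$.
\end{proof}

A fixed affine transformation with algebraic coefficients changes degrees by a bounded factor and heights by a bounded amount. It is therefore enough to prove \eqref{eq:main} with $u(\tau_0)$ in place of $\eta/\omega$. We fix $\tau_0$ as in the lemma and set
\[
z_0=z(\tau_0)\in\Qbar\setminus\{0,1\},\qquad u_0=u(\tau_0),\qquad K_0=\QQ(z_0),\qquad d_0=[K_0:\QQ].
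\]
Until the end of Section~\ref{sec:det}, the symbols $c_1,c_2,\ldots$ denote constants greater than $1$ that depend at most on $\tau_0$.

\subsection{The hypergeometric equation}\label{sec:hyp}
Let $F=E_4^{1/4}$ be the branch on $\Imm\tau>1$ that tends to $1$ at $i\infty$. Ramanujan's differential equations give
\begin{equation}\label{eq:ramanujan}
\frac{1}{2\pi i}\frac{dz}{d\tau}=z\,\frac{E_6}{E_4},\qquad
\frac{1}{2\pi i}\frac{dF}{d\tau}=\frac{F}{12}\left(E_2-\frac{E_6}{E_4}\right).
\end{equation}
In particular, $t=z-z_0$ is a local coordinate at $\tau_0$. Near $i\infty$ one has $F={}_2F_1(\frac1{12},\frac5{12};1;z)$, and the functions $F$ and $\tau F$ form a basis of the solutions of
\begin{equation}\label{eq:ode}
z(1-z)\frac{d^2y}{dz^2}+\left(1-\frac32z\right)\frac{dy}{dz}-\frac{5}{144}\,y=0
\end{equation}
(see \cite[Section 5.4]{zagier}). For a solution $y$ we put
\[
\widetilde y=y+12z\frac{dy}{dz}.
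\]
Every nonzero solution has the form $y=\ell F$, where $\ell$ is a polynomial in $\tau$ of degree at most $1$. Writing $\ell'=d\ell/d\tau$, we obtain from \eqref{eq:ramanujan} that
\begin{equation}\label{eq:riccati}
\frac{\widetilde y}{y}=\frac{E_4}{E_6}\left(E_2+\frac{6}{\pi i}\,\frac{\ell'}{\ell}\right).
\end{equation}
For $y=F$ this quotient is $u$.

A series $\sum b_nt^n$ with coefficients in a number field is called a \emph{$G$-function} if it satisfies a linear differential equation over $\Qbar(t)$ and there is a constant $c$ with the following two properties. All conjugates of $b_n$ have absolute value at most $c^{n+1}$, and the least common denominator of $b_0,\ldots,b_n$ is at most $c^{n+1}$. We need the following standard consequence of a theorem of D.~V.\ and G.~V.~Chudnovsky (see \cite[Chapter VI]{andre89} and \cite[Section 3]{andre00}).

\begin{Thm}\label{thm:G}
Suppose that an irreducible linear differential equation over $\Qbar(z)$ has a nonzero $G$-function as a solution, and let $z_0\in\Qbar$ be a nonsingular point. Then every solution in $\Qbar[[z-z_0]]$ is a $G$-function of $z-z_0$.
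\end{Thm}

This applies to \eqref{eq:ode}. Indeed, ${}_2F_1(a,b;1;z)$ is a $G$-function for rational $a$ and $b$, and its equation is irreducible when $a,b\notin\ZZ$.

\section{Fourier coefficients}\label{sec:fourier}

In this section and the next we fix integers $N$ and $k$ with
\begin{equation}\label{eq:standing}
N\geq60,\qquad k\geq N\log N,\qquad 12\mid k.
\end{equation}
In particular $k>4N$. We write $\mathcal{B}=\mathcal{B}(k,N)$, $V=V(k,N)$, and $M=\rk V$.

\subsection{Size}
We begin with a version of Hecke's bound that is uniform in the weight.

\begin{Lem}\label{lem:hecke}
There are real numbers $B_f\geq1$, for $f\in\mathcal{B}$, such that
\[
|a_l(f)|\leq B_f\,N^{k/2}\,e^{2\pi l/N}\quad\text{for all }l\geq0,
\qquad\text{and}\qquad
\sum_{f\in\mathcal{B}}\log B_f\leq c_1Nk^2.
\]
\end{Lem}

\begin{proof}
Let $\tau\in\HH$ and $v=\Imm\tau$. Let $Y\geq\sqrt3/2$ be the largest imaginary part of a point in the $\SL_2(\ZZ)$-orbit of $\tau$. The functions $v|E_2-3/(\pi v)|$, $v^2|E_4|$, $v^3|E_6|$, and $v^6|\Delta|$ are invariant under $\SL_2(\ZZ)$. Hence there is an absolute constant $c\geq1$ with
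\[
v|E_2(\tau)|\leq cY,\quad v^2|E_4(\tau)|\leq cY^2,\quad v^3|E_6(\tau)|\leq cY^3,\quad v^6|\Delta(\tau)|\leq cY^6e^{-2\pi Y}.
\]
For the monomial $f$ in \eqref{eq:monomial} it follows that
\[
v^{k/2}|f(\tau)|\leq c^{k/2}\,Y^{k/2}e^{-2\pi mY}\leq\left(\frac{ck}{m}\right)^{k/2}=:B_f.
\]
Integrating $f(\tau)q^{-l}$ along the line $v=1/N$ gives the first assertion. For each $m$ with $1\leq m\leq k/12$ there are at most $N+1$ monomials in $\mathcal{B}$, and $\sum_{m\leq k/12}\log(ck/m)=O(k)$. This gives the second assertion.
\end{proof}

\subsection{Divisibility}
For a prime $p\geq5$, the forms $E_{p-1}$ and $E_{p+1}$ lie in $\ZZ_{(p)}[E_4,E_6]$, and their $q$-expansions satisfy
\begin{equation}\label{eq:SD}
E_{p-1}\equiv1,\qquad E_{p+1}\equiv E_2\pmod p
\end{equation}
(see Swinnerton-Dyer \cite[Section 3]{SD} and Serre \cite[Section 1]{serre}). Consequently, the $q$-expansion of
\[
G_p=E_{p-1}E_2-E_{p+1}
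\]
is divisible by $p$. For example, $G_5=720\sum n\sigma_3(n)q^n$. As a \emph{polynomial} in $E_2,E_4,E_6$, however, $G_p$ is nonzero modulo $p$, because its leading coefficient $E_{p-1}$ is nonzero modulo $p$. The quotients $G_p/p$ are simple instances of the divided congruences of Katz \cite{katz}. We now count how much divisibility they produce.

Let $\PP$ be the set of primes $p$ with $k/N<p\leq k/2$. All of them are at least $5$.

\begin{Prop}\label{prop:div}
For every $p\in\PP$ there are a basis $f_1,\ldots,f_M$ of $V\otimes\ZZ_{(p)}$ and integers $0\leq s_i\leq k/p$ such that all Fourier coefficients of $f_i$ lie in $p^{s_i}\ZZ_{(p)}$. These can be chosen so that the sums $S_p=s_1+\dots+s_M$ satisfy
\[
\sum_{p\in\PP}S_p\log p\geq\frac{Mk}{2}\log N-c_2Nk^2.
\]
\end{Prop}

\begin{proof}
Put $k'=k-N-14$, so that $k'\geq k/2$. For $p\in\PP$ let $n_p=\lfloor k'/p\rfloor$. Then $1\leq n_p<N$ and $k-n_p(p+1)>0$. For $0\leq s\leq n_p$ define
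\[
V_s=G_p^{\,s}\cdot\bigl(V(k-s(p+1),\,N-s)\otimes\ZZ_{(p)}\bigr).
\]
Since $G_p$ has weight $p+1$ and degree $1$ in $E_2$, these modules form a decreasing chain with $V_0=V\otimes\ZZ_{(p)}$.

Each $V_s$ is saturated in $V_0$. To see this, suppose that $f\in V_0$ and $pf=G_p^{\,s}g\in V_s$. As $G_p$ is nonzero in the domain $\FF_p[E_2,E_4,E_6]$, the polynomial $g$ is divisible by $p$. The monomials \eqref{eq:monomial} form a basis of the polynomial ring, so $g/p$ still lies in $V(k-s(p+1),N-s)\otimes\ZZ_{(p)}$. Thus $f\in V_s$.

It follows that $V_0$ has a basis $f_1,\ldots,f_M$ containing a basis of every $V_s$. Let $s_i$ be the largest $s\leq n_p$ with $f_i\in V_s$. By \eqref{eq:SD} the Fourier coefficients of $f_i$ are divisible by $p^{s_i}$, and by \eqref{eq:rank}
\[
12S_p=12\sum_{s=1}^{n_p}\rk V_s\geq\sum_{s=1}^{n_p}(N+1-s)(k'-sp).
\]
Here
\[
\sum_{s=1}^{n_p}(k'-sp)\geq\int_1^{k'/p}(k'-sp)\,ds\geq\frac{k'^2}{2p}-k
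\qquad\text{and}\qquad
\sum_{s=1}^{n_p}s(k'-sp)\leq\frac{k^3}{p^2}.
\]
Since $k'^2\geq k^2-2k(N+14)\geq k^2-4kN$, we arrive at
\[
12S_p\geq(N+1)\left(\frac{k^2}{2p}-\frac{2kN}{p}-k\right)-\frac{k^3}{p^2}.
\]
The estimates of Mertens and Chebyshev give
\begin{equation}\label{eq:mertens}
\sum_{p\in\PP}\frac{\log p}{p}=\log N+O(1),\qquad
\sum_{p\in\PP}\log p=O(k),\qquad
\sum_{p\in\PP}\frac{\log p}{p^2}=O\!\left(\frac Nk\right),
\end{equation}
with absolute implied constants. Therefore
\[
\sum_{p\in\PP}S_p\log p\geq\frac{(N+1)k^2}{24}\log N-O\!\left(Nk^2+N^2k\log N\right).
\]
The claim follows, because $M\leq(N+1)k/12$ and $N\log N\leq k$.
\end{proof}

\section{Taylor coefficients and vector-valued forms}\label{sec:taylor}

We keep the assumptions \eqref{eq:standing} and fix an integer $T\geq k$.

\subsection{Taylor coefficients at $z_0$}
For $x\in\CC$ let $y_x$ be the solution of \eqref{eq:ode} near $z_0$ with $y_x(z_0)=1$ and $\widetilde y_x(z_0)=x$. We can write
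\[
y_x=\varphi_1+x\varphi_2,\qquad \widetilde y_x=\varphi_3+x\varphi_4
\]
with series $\varphi_1,\ldots,\varphi_4\in K_0[[t]]$ that do not depend on $x$. By Theorem~\ref{thm:G} the solutions $\varphi_1,\varphi_2$ are $G$-functions, and hence so are $\varphi_3=\widetilde\varphi_1$ and $\varphi_4=\widetilde\varphi_2$.

\begin{Def}
For $f\in V\otimes\CC$ we define $R_n(f;x)$ by
\[
y_x^N\,P_f\!\left(z,\frac{\widetilde y_x}{y_x}\right)=\sum_{n\geq0}R_n(f;x)\,t^n.
\]
\end{Def}

The expression $R_n(f;x)$ is linear in $f$. For $f\in V$ it is a polynomial in $x$ of degree at most $N$ with coefficients in $K_0$. The bound for its denominators in the next lemma comes from a device that is familiar in the theory of $G$-functions (compare \cite{andre89}). The \emph{length} of a polynomial is the sum of the absolute values of its coefficients.

\begin{Lem}\label{lem:arith}
There is a positive integer $\delta$ with $\log\delta\leq c_3T\log N$ such that, for $f\in V$ and $n<T$, the coefficients of $\delta R_n(f;x)$ are algebraic integers. If $f\in\mathcal{B}$ and $n<T$, then the image of $R_n(f;x)$ under any embedding $K_0\to\CC$ has length at most $c_4^T$.
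\end{Lem}

\begin{proof}
We may assume that $f\in\mathcal{B}$. By \eqref{eq:Pf},
\begin{equation}\label{eq:explicit}
\sum_{n\geq0}R_n(f;x)\,t^n=(\varphi_1+x\varphi_2)^{N-b}(\varphi_3+x\varphi_4)^b(z_0+t)^m(1-z_0-t)^{(b+\beta)/2}.
\end{equation}
Let $\delta_n$ be the least common denominator of the coefficients of $1,t,\ldots,t^n$ in the four series $\varphi_i$. Choose $c\geq2$, depending only on $\tau_0$, such that $\delta_n\leq c^{n+1}$, such that all conjugates of the $n$-th coefficients of the $\varphi_i$ are bounded by $c^{n+1}$, and such that all conjugates of $z_0$ and $1-z_0$ are bounded by $c$.

If $n_1\geq\dots\geq n_N\geq0$ have sum less than $T$, then $n_i\leq T/i$. Hence we may take
\[
\delta=\delta_*^{\,k}\prod_{i=1}^N\delta_{\lfloor T/i\rfloor},
\]
where $\delta_*$ is a denominator of $z_0$. The product is at most $c^{\,T(1+\log N)+N}$, which proves the first assertion.

For the second assertion, replace all coefficients in the factors of \eqref{eq:explicit} by the absolute values of their images, and set $x=1$ and $t=1/(2c)$. This bounds the length of the image of $R_n(f;x)$ by $(2c)^n(4c)^N(c+1)^k$. It remains to note that $N\leq k\leq T$.
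\end{proof}

When $x$ is close to $u_0$, the linear form $f\mapsto R_n(f;x)$ is close to a combination of Fourier coefficients.

\begin{Lem}\label{lem:close}
Let $L\geq1$ be an integer, let $n<T$, and let $\xi\in\CC$ satisfy $|\xi-u_0|\leq e^{-L}$. There are complex numbers $\gamma_0,\ldots,\gamma_{L-1}$ such that
\[
\Bigl|R_n(f;\xi)-\sum_{l<L}\gamma_l\,a_l(f)\Bigr|\leq c_5^T\,B_f\,N^{k/2}\,e^{-L}
\qquad\text{for all }f\in\mathcal{B}.
\]
\end{Lem}

\begin{proof}
By \eqref{eq:riccati} we have $y_{u_0}=F/F(\tau_0)$. Thus \eqref{eq:dehom} gives
\[
\sum_{n\geq0}R_n(f;u_0)\,t^n=\psi(\tau)f(\tau),\qquad\text{where }\psi=F(\tau_0)^{-N}F^{N-k}.
\]
Let $\gamma_l$ be the coefficient of $t^n$ in $\psi\,q^l$. Fix $0<\rho<1$, depending only on $\tau_0$, such that $\tau$ is a holomorphic function of $t$ with $\Imm\tau>1$ on the disc $|t|\leq\rho$. On this disc we have $|\psi|\leq c^k$ for a constant $c=c(\tau_0)$, and Lemma~\ref{lem:hecke} gives
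\[
\Bigl|\sum_{l\geq L}a_l(f)q^l\Bigr|\leq B_fN^{k/2}\sum_{l\geq L}e^{-\pi l}\leq B_fN^{k/2}e^{-L}.
\]
By Cauchy's inequality,
\[
\Bigl|R_n(f;u_0)-\sum_{l<L}\gamma_l\,a_l(f)\Bigr|\leq\rho^{-T}c^kB_fN^{k/2}e^{-L}.
\]
Finally, Lemma~\ref{lem:arith} shows that $|R_n(f;\xi)-R_n(f;u_0)|\leq N(|u_0|+1)^Nc_4^Te^{-L}$.
\end{proof}

\subsection{A zero estimate}
Quasimodular forms of depth at most $N$ correspond to modular forms with values in $\Sym^N(\CC^2)$, by a construction originating with Kuga and Shimura \cite{KS}. Taking a Wronskian then bounds the order of vanishing at $i\infty$, as in work of Pellarin \cite{pellarin}. We need the following variant, which also takes into account the point $\tau_0$.

\begin{Prop}\label{prop:zero}
Let $x_1,\ldots,x_d\in\CC$ be distinct, where $d\leq N+1$. Suppose that $f\in V\otimes\CC$ is nonzero and that $R_n(f;x_i)=0$ for all $n<T$ and all $i$. Then
\[
\ord_\infty f+d(T-N)\leq\frac{(N+1)k}{12}.
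\]
\end{Prop}

\begin{proof}
Write $f=\sum_{b\leq N}g_bE_2^b$ with modular forms $g_b$. For a polynomial $\ell$ in $\tau$ of degree at most $1$ put
\[
f_\ell=\sum_{b=0}^Ng_b\,\ell^{N-b}\left(E_2\,\ell+\frac{6}{\pi i}\,\ell'\right)^b.
\]
This is a homogeneous polynomial of degree $N$ in the two coefficients of $\ell$. Hence there is a unique linear map $\Phi$ from the space $\CC[\tau]_{\leq N}$ of polynomials of degree at most $N$ to the holomorphic functions on $\HH$, such that $\Phi(\ell^N)=f_\ell$. Note that $\Phi(1)=f$.

Let $\gamma\in\SL_2(\ZZ)$, let $J(\tau)$ be its factor of automorphy, and put $\ell^\gamma(\tau)=J(\tau)\ell(\gamma\tau)$. The transformation law $E_2(\gamma\tau)=J^2E_2(\tau)+\frac{6}{\pi i}JJ'$ implies
\[
\left(E_2+\frac{6}{\pi i}\frac{\ell'}{\ell}\right)(\gamma\tau)
=J(\tau)^2\left(E_2+\frac{6}{\pi i}\frac{(\ell^\gamma)'}{\ell^\gamma}\right)(\tau),
\]
and therefore
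\[
f_\ell(\gamma\tau)=J(\tau)^{k-N}f_{\ell^\gamma}(\tau).
\]
So $\Phi$ is a vector-valued modular form of weight $k-N$ for the representation of $\SL_2(\ZZ)$ on $\CC[\tau]_{\leq N}\simeq\Sym^N(\CC^2)$. This representation is irreducible, and the kernel of $\Phi$ is a proper subrepresentation. Hence $\Phi$ is injective.

Let $W$ be the Wronskian, with respect to $\tau$, of the images under $\Phi$ of a basis of $\CC[\tau]_{\leq N}$. It is not identically zero, and a change of basis multiplies it by a nonzero constant. Since the representation has determinant $1$, the function $W$ transforms like a modular form of weight
\[
(N+1)(k-N)+N(N+1)=(N+1)k.
\]
Every function in the image of $\Phi$ is a polynomial in $\tau$ whose coefficients are convergent power series in $q$. Using a basis that contains $1$, we see that $|W|$ is bounded by $|q|^{\ord_\infty f}$ times a power of $\Imm\tau$, as $\tau\to i\infty$ in a vertical strip. Thus $W$ is a holomorphic modular form with $\ord_\infty W\geq\ord_\infty f$.

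Now write $y_{x_i}=\ell_iF$. The $\ell_i$ are pairwise non-proportional, because the $x_i$ are distinct. As $d\leq N+1$, the powers $\ell_1^N,\ldots,\ell_d^N$ are part of a basis of $\CC[\tau]_{\leq N}$. By \eqref{eq:dehom} and \eqref{eq:riccati},
\[
\sum_{n\geq0}R_n(f;x_i)\,t^n=F^{N-k}f_{\ell_i}.
\]
Each $f_{\ell_i}$ therefore vanishes to order at least $T$ at $\tau_0$, and its first $N$ derivatives vanish to order at least $T-N$. Hence $\ord_{\tau_0}W\geq d(T-N)$. Since $\tau_0$ is not an elliptic point, the valence formula gives $\ord_\infty W+\ord_{\tau_0}W\leq(N+1)k/12$.
\end{proof}

\section{The approximation measure}\label{sec:det}

In this section we prove Theorem~\ref{thm:main}. Let $\xi$ be an algebraic number and put $h=h(\xi)$. Since the right-hand side of \eqref{eq:main} decreases with $d$, we may take $d=[K_0(\xi):K_0]$. Let $\xi_1,\ldots,\xi_d\in\CC$ be the conjugates of $\xi$ over $K_0$, and let $K=K_0(\xi_1,\ldots,\xi_d)$ and $e=[K:\QQ]$.

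\subsection{The determinant}
Let $A\geq4$ and $B\geq40A$ be integers. They will be chosen at the end of the proof, in terms of $\tau_0$ alone, and the constants $c_i$ do not depend on them. Put
\[
N=\lceil Bd\log(2d)\rceil,
\]
let $k$ be the least multiple of $12$ with $k\geq B(dh+N\log N)$, and set
\[
T=Ak,\qquad L=\frac{(N+1)k}{12}-d(T-N)+1.
\]
Then $N\geq24Ad$, and \eqref{eq:standing} holds. Moreover $dT\leq Nk/24$, so that
\begin{equation}\label{eq:L}
\frac{Nk}{24}\leq L\leq\frac{(N+1)k}{12}.
\end{equation}

Let $r$ be the dimension of the space of $f\in V\otimes\CC$ with $a_l(f)=0$ for all $l<L$. By \eqref{eq:rank},
\[
r\geq M-L\geq dT-dN-1-\frac{(N+1)(N+14)}{12}\geq dT-N^2.
\]
On the other hand $dT\geq4BdN\log N\geq4Bd\log(2d)\,N\geq2N^2$. Hence
\begin{equation}\label{eq:r}
r\geq\frac{dT}{2}=\frac{Adk}{2}.
\end{equation}

By Proposition~\ref{prop:zero} and the definition of $L$, the linear forms
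\[
a_l\quad(l<L)\qquad\text{and}\qquad R_n(\,\cdot\,;\xi_i)\quad(n<T,\ 1\leq i\leq d)
\]
have no common nonzero zero in $V\otimes\CC$. So they span its dual. We choose $M-r$ of the forms $a_l$ that span the same space as all the $a_l$ with $l<L$. We complete them to a basis of the dual by $r$ forms
\[
R_{n_\nu}(\,\cdot\,;\xi_{i_\nu}),\qquad 1\leq\nu\leq r.
\]

\begin{Def}
Let $\D$ be the determinant of the $M\times M$ matrix whose rows list the values of these linear forms on $\mathcal{B}$. We call the first $M-r$ rows the \emph{Fourier rows} and the other $r$ rows the \emph{Taylor rows}.
\end{Def}

By construction $\D$ is a nonzero element of $K$. For a place $v$ of $\QQ$ and $\sigma\in\Sigma_v$ we abbreviate
\[
h_\sigma=N\sum_{\nu=1}^r\log^+|\sigma\xi_{i_\nu}|_v.
\]
Conjugate numbers have the same height, so \eqref{eq:height} gives
\begin{equation}\label{eq:hsum}
\frac1e\sum_v\sum_{\sigma\in\Sigma_v}h_\sigma=rNh.
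\end{equation}

\subsection{Local estimates}
We estimate $\D$ first at the finite places and then at the infinite ones.

\begin{Lem}\label{lem:finite}
We have
\[
\frac1e\sum_p\sum_{\sigma\in\Sigma_p}\bigl(\log|\sigma\D|_p-h_\sigma\bigr)
\leq-\frac{Mk}{2}\log N+c_2Nk^2+c_6\,rT\log N.
\]
\end{Lem}

\begin{proof}
Let $\sigma\in\Sigma_p$ and $f\in V\otimes\ZZ_{(p)}$. Then $|a_l(f)|_p\leq1$, and by Lemma~\ref{lem:arith}
\[
|\sigma R_{n_\nu}(f;\xi_{i_\nu})|_p\leq|\delta|_p^{-1}\max(1,|\sigma\xi_{i_\nu}|_p)^N.
\]
For every prime $p$ this gives
\[
\log|\sigma\D|_p-h_\sigma\leq-r\log|\delta|_p.
\]
If $p\in\PP$, we replace $\mathcal{B}$ by the basis of Proposition~\ref{prop:div}, which does not change $|\sigma\D|_p$. In each term of the expansion of the determinant, all but $r$ of the columns contribute an entry from a Fourier row. The product of these entries has valuation at least $S_p-rk/p$. Hence
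\[
\log|\sigma\D|_p-h_\sigma\leq-r\log|\delta|_p-\left(S_p-\frac{rk}{p}\right)\log p
\qquad(p\in\PP).
\]
We average over $\sigma$ and sum over $p$. We have $-\sum_p\log|\delta|_p=\log\delta\leq c_3T\log N$, and $\sum_{p\in\PP}(\log p)/p=O(\log N)$ by \eqref{eq:mertens}. As $k\leq T$, the claim follows from Proposition~\ref{prop:div}.
\end{proof}

\begin{Lem}\label{lem:infinite}
Suppose that $|\xi-u_0|\leq\exp(-L)$. Then
\[
\frac1e\sum_{\sigma\in\Sigma_\infty}\bigl(\log|\sigma\D|-h_\sigma\bigr)
\leq\frac{Mk}{2}\log N+c_7Nk^2+c_8\,rT-\frac{rL}{dd_0}.
\]
\end{Lem}

\begin{proof}
Let $\sigma\in\Sigma_\infty$. We call an index $\nu$ \emph{close} for $\sigma$ if $\sigma$ is the identity on $K_0$ and $\sigma\xi_{i_\nu}=\xi$, and we let $r_\sigma$ be the number of close indices. For fixed $\nu$ these conditions prescribe the restriction of $\sigma$ to the field $K_0(\xi_{i_\nu})$, which has degree $dd_0$. They hold for exactly $e/(dd_0)$ embeddings, so
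\begin{equation}\label{eq:close}
\frac1e\sum_{\sigma\in\Sigma_\infty}r_\sigma=\frac{r}{dd_0}.
\end{equation}

Apply $\sigma$ to the matrix defining $\D$, and consider the column of $f\in\mathcal{B}$. The Fourier rows are rational and do not change. For $l<L$ we have $2\pi l/N\leq k$ by \eqref{eq:L}. So by Lemma~\ref{lem:hecke} their entries are at most
\[
B_fN^{k/2}\exp(k).
\]
By Lemma~\ref{lem:arith}, the entry in the Taylor row with index $\nu$ is at most
\[
c_4^T\max(1,|\sigma\xi_{i_\nu}|)^N\leq B_fN^{k/2}\,c_4^T\max(1,|\sigma\xi_{i_\nu}|)^N.
\]
If $\nu$ is close, this entry equals $R_{n_\nu}(f;\xi)$. Every form $a_l$ with $l<L$ is a linear combination of the Fourier rows. By Lemma~\ref{lem:close} we may therefore subtract a combination of Fourier rows from this row, after which its entries are at most
\[
B_fN^{k/2}\,c_5^T\exp(-L).
\]
These operations do not change the determinant. Expanding it, we obtain
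\[
\log|\sigma\D|\leq\log M!+\sum_{f\in\mathcal{B}}\log B_f+\frac{Mk}{2}\log N+Mk+rT\log(c_4c_5)+h_\sigma-r_\sigma L.
\]
Since $M\leq Nk\leq k^2$, both $\log M!$ and $Mk$ are $O(Nk^2)$. The claim now follows from Lemma~\ref{lem:hecke} and \eqref{eq:close}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that $|\xi-u_0|\leq\exp(-L)$. We add the inequalities of Lemmas~\ref{lem:finite} and~\ref{lem:infinite}. The terms $\frac{Mk}{2}\log N$ cancel, and by \eqref{eq:product} and \eqref{eq:hsum} the left-hand sides add up to $-rNh$. This yields
\begin{equation}\label{eq:key}
\frac{rL}{dd_0}\leq c_9Nk^2+c_9\,rT\log N+rNh.
\end{equation}
Multiplying by $d/(rNk)$ and using \eqref{eq:L} and \eqref{eq:r}, we find
\begin{equation}\label{eq:final}
\frac{1}{24d_0}\leq\frac{2c_9}{A}+c_9A\,\frac{d\log N}{N}+\frac{dh}{k}.
\end{equation}
By the definitions of $N$ and $k$, we have
\[
\frac{d\log N}{N}\leq\frac{\log(2B)+2\log(2d)}{B\log(2d)}\leq\frac{2\log(2B)+2}{B}
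\qquad\text{and}\qquad\frac{dh}{k}\leq\frac1B.
\]
We now choose $A\geq100c_9d_0$, and then $B$ so large that the last two terms of \eqref{eq:final} have sum less than $1/(48d_0)$. These choices depend only on $\tau_0$, and with them \eqref{eq:final} is false. Hence
\[
\log|\xi-u_0|>-L\geq-Nk.
\]
With $B$ fixed we have $N\ll d\log2d$ and $k\ll dh+d(\log2d)^2$. This proves \eqref{eq:main} for $u_0$, and Lemma~\ref{lem:reduce} gives it for $\eta/\omega$.
\end{proof}

\begin{rmk}\label{rmk:log}
Without Proposition~\ref{prop:div}, the first term on the right of \eqref{eq:key} would carry a factor $\log N$. We would then need $A$ of order $\log N$, which costs a further factor $\log2d$ in $w_d$. The factor $\log2d$ that remains in our bound for $w_d$ comes from the second term. This term accounts for the denominators $\delta$ of the Taylor rows and for the divisibility lost by including these rows.
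\end{rmk}

\section{Transcendence measures}\label{sec:poly}

The passage from Theorem~\ref{thm:main} to Theorem~\ref{thm:poly} follows standard lines (compare \cite{bugeaud}). We give the details. In this section implied constants may depend on $\theta$.

\begin{Lem}\label{lem:dependent}
Let $\theta$ be a transcendental number that is algebraic over $\QQ(\eta/\omega)$. Then \eqref{eq:main} holds with $\theta$ in place of $\eta/\omega$, for a suitable constant $C$.
\end{Lem}

\begin{proof}
Let $Q\in\ZZ[X,Y]$ be irreducible with $Q(\eta/\omega,\theta)=0$. As $\theta$ is transcendental, $Q(X,\theta)$ is irreducible over $\QQ(\theta)$, so $\eta/\omega$ is a simple root of it. Let $\xi$ be an algebraic number of degree at most $d$ that is sufficiently close to $\theta$. Then $Q(X,\xi)$ is a nonzero polynomial, and by the implicit function theorem it has a root $\xi'$ with $|\eta/\omega-\xi'|\ll|\theta-\xi|$. We have $\deg\xi'\ll d$ and $h(\xi')\ll h(\xi)+1$. It remains to apply Theorem~\ref{thm:main} to $\xi'$.
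\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:poly}]
First let $Q\in\ZZ[X]$ be irreducible of degree $n\geq1$, with Mahler measure $\mathrm{M}(Q)$. Let $\xi$ be a root of $Q$ nearest to $\theta$, so that $\log\mathrm{M}(Q)=nh(\xi)$. Every other root $\xi'$ satisfies $|\xi-\xi'|\leq2|\theta-\xi'|$. Hence
\[
|Q'(\xi)|\,|\theta-\xi|\leq2^{n-1}|Q(\theta)|.
\]
The length of $Q'$ is at most $n2^n\mathrm{M}(Q)$, and the resultant of $Q$ and $Q'$ is a nonzero integer. Therefore
\[
1\leq|Q'(\xi)|\,\bigl(n2^n\mathrm{M}(Q)^2\bigr)^{n-1}.
\]
Together with Lemma~\ref{lem:dependent}, these two inequalities give
\[
-\log|Q(\theta)|\leq C'\,n\log(2n)\left(\log\mathrm{M}(Q)+n(\log2n)^2\right)
\]
for a constant $C'=C'(\theta)$.

Now write $P$ as a nonzero integer times a product of irreducible polynomials $Q_i$ of positive degree. We have
\[
\sum_i\deg Q_i\leq d,\qquad \sum_i\log\mathrm{M}(Q_i)\leq\log H(P)+\log(d+1).
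\]
Adding the bounds for the $Q_i$ gives the asserted measure.

Letting $H(P)\to\infty$ with $d$ fixed, we get the upper bound for $w_d(\theta)$. With $s=\deg P+\log H(P)\geq1$, the measure also gives $-\log|P(\theta)|\leq C''s^2(\log2s)^3$ for a constant $C''$. So the type is at most $2$. The lower bounds are the consequences of the box principle recalled in the introduction.
\end{proof}

\section{Examples}\label{sec:examples}

\subsection{Complete elliptic integrals}
Let $0<\kappa<1$ be algebraic, and let
\[
K(\kappa)=\int_0^{\pi/2}\frac{d\phi}{\sqrt{1-\kappa^2\sin^2\phi}},\qquad
E(\kappa)=\int_0^{\pi/2}\sqrt{1-\kappa^2\sin^2\phi}\;d\phi.
\]
Consider the lattice of the curve $y^2=4(x-e_1)(x-e_2)(x-e_3)$ with
\[
e_1=\frac{2-\kappa^2}{3},\qquad e_2=\frac{2\kappa^2-1}{3},\qquad e_3=-\frac{1+\kappa^2}{3}.
\]
It has the period $\omega=2K(\kappa)$, whose quasi-period is $\eta=2E(\kappa)-2e_1K(\kappa)$. Thus $\eta/\omega=E(\kappa)/K(\kappa)-e_1$, and we obtain the following.

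\begin{Cor}
For every algebraic $\kappa$ with $0<\kappa<1$, the number $E(\kappa)/K(\kappa)$ has transcendence type $2$, and its Mahler exponents satisfy $d\leq w_d\ll_\kappa d\log2d$.
\end{Cor}

\subsection{Gamma values}
For the curve $y^2=4x^3-4x$ we have $\omega=\Gamma(1/4)^2/\sqrt{8\pi}$ and $\eta=\pi/\omega$, so that
\[
\frac{\eta}{\omega}=\frac{8\pi^2}{\Gamma(1/4)^4}.
\]
For the curve $y^2=4x^3-4$ we have $\omega=\Gamma(1/3)^3/(2^{4/3}\pi)$ and $\eta=2\pi/(\sqrt3\,\omega)$, so that
\[
\frac{\eta}{\omega}=\frac{2^{11/3}\pi^3}{\sqrt3\,\Gamma(1/3)^6}.
\]
Theorem~\ref{thm:poly} and the reflection formula now give our last result.

\begin{Cor}
Each of the numbers
\[
\frac{\Gamma(1/4)}{\sqrt\pi},\qquad\frac{\Gamma(1/4)}{\Gamma(3/4)},\qquad\frac{\Gamma(1/3)}{\sqrt\pi},\qquad\frac{\Gamma(1/3)}{\Gamma(2/3)}
\]
has transcendence type $2$, and its Mahler exponents satisfy $d\leq w_d\ll d\log2d$.
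\end{Cor}

\end{document}
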